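\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{P_{\Omega}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\restrict}{\mathbin{\vrule height 1.4ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Osc}{Osc}

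\title[Free-boundary regularity in Lipschitz domains]{Free-boundary regularity for almost-minimizers of the relative perimeter in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an almost-minimizer of the relative perimeter in an arbitrary Lipschitz domain $\Omega\subset\R^n$, $n\ge3$. We prove that its free boundary $\Gamma$ is $(n-2)$-rectifiable with locally finite measure, and that at almost every point of $\Gamma$ the interface has a unique tangent half-hyperplane, which obeys Young's law. We then prove a scale-invariant square function estimate up to the boundary. For minimizers it bounds the integral of $|A|^2\dist(\cdot,\de\Omega)$, and is a nonlinear version of the estimate of Jerison and Kenig for the Neumann problem. In $\R^3$ the free boundary is uniformly rectifiable. Finally, we construct a minimizer whose interface fails to be a topological manifold on a subset of $\Gamma$ of positive measure, so that classical partial regularity is false in Lipschitz domains.
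\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be an open set with Lipschitz boundary, and let $E\subset\Omega$ be an almost-minimizer of the relative perimeter. We call \emph{interface} the support $M$ of the relative perimeter measure $\mu$ of $E$, and \emph{free boundary} the set $\Gamma=M\cap\de\Omega$. The purpose of this paper is to describe $M$ near $\Gamma$ with no further assumption on $\Omega$.

For smooth containers the picture is classical. If $\de\Omega$ is of class $C^2$ and $E$ is a minimizer, then by the work of Gr\"uter and Jost \cite{GJ,Gr}, outside a closed set of dimension at most $n-8$:
\begin{itemize}
\item[(i)] $M$ is a $C^{1,\alpha}$ hypersurface with boundary $\Gamma$;
\item[(ii)] $M$ meets $\de\Omega$ orthogonally (Young's law).
\end{itemize}
De Philippis and Maggi \cite{DPM} proved partial regularity and Young's law for anisotropic capillarity energies in $C^{1,1}$ domains. The results available for non-smooth containers require a specific geometry. Wedges were studied by Simon \cite{Si80} and by Hildebrandt and Sauvigny \cite{HiSa}, while Edelen and Li \cite{EL} proved an Allard-type theorem in domains modeled on convex polyhedra. For the behavior at the vertices of a convex domain, see \cite{LV2,Vi}.

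The problem of extending the regularity theory to Lipschitz domains was raised by Leonardi and Vianello \cite{LV}. As a first step, they proved a monotonicity inequality at the points $x\in\de\Omega$ that satisfy a \emph{visibility property}, and deduced that at such points the density exists and the blow-ups are cones. Visibility forces $\Omega$ to have a tangent cone at $x$. In a general Lipschitz domain one cannot count on this, not even almost everywhere on $\Gamma$. Indeed, $\Gamma$ is expected to have dimension $n-2$, so nothing prevents it from lying in the $\Hau^{n-1}$-negligible set where $\de\Omega$ has no tangent cone. As far as we know, even the finiteness of $\Hau^{n-2}(\Gamma)$ was open in this generality.

We show that (i) and (ii) survive in every Lipschitz domain in a measure-theoretic and quantitative form, and that (i) does not survive in its classical form.

\subsection{Description of the setting and of the results}
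We use the almost-minimality of \cite{LV}, with a gauge that does not depend on the point:
\[
\pr(E;B_r(x))\le\pr(F;B_r(x))+\psi(r)\,|E\Delta F|^{\frac{n-1}{n}}
\qquad\text{whenever }E\Delta F\Subset B_r(x).
\]
We assume that $r^{-1}\sqrt{\psi(r)}$ is summable near $0$. This is Tamanini's condition for interior $C^1$ regularity \cite{Ta}, and it holds for $\Lambda$-minimizers and relative isoperimetric sets. All the estimates below hold on small balls, with constants that depend only on $n$ and on the Lipschitz constant of $\de\Omega$.

The first main result describes the free boundary. In Theorems \ref{thm:layer} and \ref{thm:structure} we prove that $\Gamma$ is $(n-2)$-rectifiable and that
\[
\Hau^{n-2}(\Gamma\cap B_r(x))\le Cr^{n-2}.
\]
Moreover, at $\Hau^{n-2}$-almost every $x\in\Gamma$ the rescalings $(M-x)/r$ converge, as $r\to0$, to a \emph{unique half-hyperplane} with multiplicity one. In particular, the density exists and equals $1/2$. The outer conormal of this half-hyperplane belongs to the Clarke normal cone of $\Omega$ at $x$, and it is the outer normal to $\Omega$ if $\de\Omega$ is differentiable at $x$. The rescalings of $\Omega$ itself are not required to converge. We note that \cite{LV} works at a prescribed point and only needs the summability of $r^{-1}\psi(r)$, so the two results are complementary.

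The second main result, Theorem \ref{thm:square}, is quantitative. Let $d=\dist(\cdot,\de\Omega)$, and let $\Exc(x,r)$ be the mean square oscillation of the normal to $M$ in $B_r(x)$. For $x_0\in\de\Omega$ we prove that
\begin{equation}\label{eq:introsq}
\int_0^R\int_{B_R(x_0)\cap\{d<r\}}\Exc(x,r)\,d\mu(x)\,\frac{dr}{r^2}\le CR^{n-2}.
\end{equation}
If $E$ is a minimizer and $A$ is the second fundamental form of $M$, this gives
\begin{equation}\label{eq:introA}
\int_{B_R(x_0)}|A|^2\,\dist(x,\de\Omega)\,d\mu(x)\le CR^{n-2}.
\end{equation}
The linear model of \eqref{eq:introA} is the bound on $\int|\nabla^2u|^2\,d$ for a harmonic function with $L^2$ Neumann data in a Lipschitz domain, which follows from the theorems of Jerison--Kenig \cite{JK} and Dahlberg \cite{Da}. For $n=3$ we also show that $\Gamma$ is Ahlfors regular and uniformly rectifiable (Corollary \ref{cor:UR}).

Finally, Theorem \ref{thm:example} shows that these statements cannot be upgraded to partial regularity. For every $n\ge3$ there are a Lipschitz domain and a minimizer such that $M$ is not a topological manifold, with or without boundary, near any point of a set $Z\subset\Gamma$ with $\Hau^{n-2}(Z)>0$. Since $M$ has a tangent half-hyperplane at almost every point of $Z$, no $\e$-regularity theorem holds in this class of domains.

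The proofs use no monotonicity formula for $E$. We first slide $E$ into the wall and obtain that a layer of width $t$ along $\de\Omega$ contains $O(t)$ of perimeter. Sliding competitors are used in \cite{DPM} to bound the perimeter of the wetted region on a flat wall, and transversal vector fields are used in \cite{Si80,EL} to control the first variation at corners. Here they are combined with a multiscale argument, since almost-minimizers have no Euler--Lagrange equation. It follows that $M$ has a boundary of finite mass in the sense of currents. Where the orientation of this boundary is almost constant, the theorem of Hardt and Simon \cite{HS} forces $M$ to be almost flat, whatever the shape of $\Omega$. For \eqref{eq:introsq}, we control the oscillation of the orientation by a telescoping sum, in the spirit of quantitative differentiation \cite{Ch}. We then transfer this control to $M$ by De Giorgi's linearization, which leads to a Dirichlet problem rather than to a Neumann one.

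\section{Preliminaries}

Since our results are local, from now on
\[
\Omega=\{(x',x_n)\in\R^n:\ x_n>\omega(x')\},
\]
where $\omega:\R^{n-1}\to\R$ is $L$-Lipschitz. We set $\pi(x)=x'$ and $d(x)=\dist(x,\de\Omega)$, so that $x_n-\omega(x')\le(1+L)d(x)$ on $\Omega$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$ and $L$. We write $B_r=B_r(0)$. Closed sets are said to converge if they do so in the sense of Kuratowski.

We refer to \cite{Ma} for sets of finite perimeter and to \cite{Si83} for currents. Let $\pr(E;V)=P(E;V\cap\Omega)$. If $E\subset\Omega$ has finite relative perimeter on the compact subsets of an open set $U$, we define in $U$
\[
\mu=\Hau^{n-1}\restrict(\de^*E\cap\Omega),\qquad M=\spt\mu,\qquad\Gamma=M\cap\de\Omega,\qquad\sigma=\Hau^{n-2}\restrict\Gamma .
\]
We denote by $\nu$ the inner normal of $E$, and by $\dv_EX=\dv X-\langle\nu,(\nabla X)\nu\rangle$ the tangential divergence. The \emph{excess} is
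\[
\Exc(x,r)=\min_{|a|=1}\ r^{1-n}\int_{B_r(x)}|\nu-a|^2\,d\mu .
\]
Clearly $\Exc(y,s)\le(r/s)^{n-1}\Exc(x,r)$ if $B_s(y)\subset B_r(x)$. Objects associated with a sequence $(\Omega_j,E_j)$ will carry the index $j$.

The set $E$ has locally finite perimeter in $U$, and $\de\cur{E}=T_E+\cur{\Sigma_E}$. Here $T_E$ is the multiplicity-one current carried by $\de^*E\cap\Omega$, while the \emph{wetted region} $\Sigma_E=\de^*E\cap\de\Omega$ is oriented as $\de\Omega$. Hence $\de T_E$ is supported in $\de\Omega$, where $\pi$ is bi-Lipschitz, and
\begin{equation}\label{eq:wet}
\pi_\#\de T_E=\pm\,\de\cur{\pi(\Sigma_E)}.
\end{equation}

We will use the following known results.

\begin{theorem}[Boundary rectifiability, {\cite[Theorem 30.3]{Si83}}]\label{thm:BR}
If the boundary of an integer rectifiable current has locally finite mass, then it is integer rectifiable.
\end{theorem}

\begin{theorem}[Hardt--Simon \cite{HS}]\label{thm:HS}
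Let $T$ be an area-minimizing integer rectifiable $(n-1)$-current in $\R^n$, such that $\de T=\cur{\ell}$ for an affine $(n-2)$-plane $\ell$. Near each point of $\ell$, either $T$ is a smooth multiplicity-one hypersurface with boundary $\ell$, or it is carried by a smooth hypersurface containing $\ell$, with multiplicities $m$ and $m+1$ on the two sides of $\ell$, for some $m\ge1$.
\end{theorem}

\begin{theorem}[Interior regularity]\label{thm:int}
Let a set minimize the perimeter in $B_r(x)$, and let $x$ belong to the support of its perimeter measure $\mu$. This support is a smooth minimal hypersurface outside a closed set of dimension at most $n-8$. Moreover, with constants depending only on $n$:
\begin{itemize}
\item[(i)] {\rm(De Giorgi, see \cite[Part III]{Ma})} if $\Exc(x,r)$ is small enough, then $\Exc(x,\theta r)\le C\theta^2\Exc(x,r)$ for $0<\theta<1$;
\item[(ii)] {\rm(Schoen--Simon \cite[Lemma 1]{SS})} $\int_{B_{r/2}(x)}|A|^2\,d\mu\le Cr^{n-3}\Exc(x,r)$.
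\end{itemize}
\end{theorem}

\section{Almost minimality}

In this section we fix the class of almost-minimizers and collect its basic properties. The arguments are standard (compare \cite[Section 3]{LV}), but we need constants that are uniform with respect to the point and to the domain.

Let $\psi:(0,\infty)\to[0,\infty)$ be non-decreasing, with
\[
D(r):=\int_0^r\frac{\sqrt{\psi(s)}}{s}\,ds<\infty .
\]
Note that $\sum_{k\ge0}\sqrt{\psi(2^{-k}r)}\le2D(2r)$.

\begin{definition}
A set $E\subset\Omega$, with finite relative perimeter on the compact subsets of an open set $U$, is a \emph{$\psi$-minimizer in $U$} if
\begin{equation}\label{eq:AM}
\pr(E;B_r(x))\le\pr(F;B_r(x))+\psi(r)|E\Delta F|^{\frac{n-1}{n}}
\end{equation}
for all $B_r(x)\Subset U$ and all $F\subset\Omega$ with $E\Delta F\Subset B_r(x)$. It is a \emph{minimizer} if $\psi=0$, and an \emph{entire minimizer} if in addition $U=\R^n$. A ball $B_r(x)$ is \emph{admissible} if $B_{Kr}(x)\subset U$ and $D(Kr)\le\e_0$.
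\end{definition}

Each statement about admissible balls is meant to hold for $K$ large enough and $\e_0$ small enough, depending only on $n$ and $L$. There are finitely many such statements, so a single choice works for all of them. Every point of $U$ is the center of an admissible ball, and a ball contained in an admissible one is admissible. The set $\Omega\setminus E$ is also a $\psi$-minimizer, and $(E-x)/r$ is a $\psi(r\,\cdot)$-minimizer relative to $(\Omega-x)/r$. In what follows, $E$ is a $\psi$-minimizer in $U$.

\subsection{Density estimates}

\begin{lemma}\label{lem:dens}
If $B_r(x)$ is admissible, then $\mu(B_r(x))\le Cr^{n-1}$. If moreover $x\in M$, then $\mu(B_r(x))\ge cr^{n-1}$, and both $E$ and $\Omega\setminus E$ have volume at least $cr^n$ in $B_r(x)$.
\end{lemma}

\begin{proof}
Let $m(s)=|E\cap B_s(x)|$. Comparing $E$ with $E\setminus B_s(x)$ gives
\[
\mu(B_s(x))\le m'(s)+\psi(3r)\,m(s)^{\frac{n-1}{n}}\qquad\text{for a.e. }s<2r,
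\]
whence the upper bound. The map $x\mapsto(x',x_n-\omega(x'))$ is bi-Lipschitz and sends $\Omega$ onto a half-space. Therefore $|F|^{(n-1)/n}\le C\pr(F;\R^n)$ for all bounded $F\subset\Omega$. Taking $F=E\cap B_s(x)$ and using that $\psi(3r)$ is small, we get $m^{(n-1)/n}\le Cm'$. If $x\in M$, then $m>0$, and so $m(s)\ge cs^n$. The same holds for $\Omega\setminus E$. The lower bound on $\mu$ follows from the relative isoperimetric inequality in the intersection of the half-space with a ball centered in its closure, transported by the same map.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:comp}
Let $\Omega_j$ be epigraphs of $L$-Lipschitz functions $\omega_j$, with $d_j(0)$ bounded. Let $E_j\subset\Omega_j$ be $\psi_j$-minimizers in $B_{R_j}$, with $R_j\to\infty$ and $D_j(R_j)\to0$. Up to subsequences, $\omega_j\to\omega$ locally uniformly and $E_j\to E$ in $L^1_{\rm loc}$, where $E$ is an entire minimizer relative to the epigraph $\Omega$ of $\omega$. Moreover:
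\begin{itemize}
\item[(i)] $M_j\to M$, and $\int\varphi(x,\nu_j)\,d\mu_j\to\int\varphi(x,\nu)\,d\mu$ for all $\varphi\in C_c(\R^n\times\mathbb S^{n-1})$;
\item[(ii)] $\Exc_j(x_j,r)\to\Exc(x,r)$ if $x_j\to x$;
\item[(iii)] near a point of $\Omega$ where $M$ is smooth, $M_j$ is a $C^1$ graph for large $j$, and it converges to $M$ in $C^1$.
\end{itemize}
\end{lemma}

\begin{proof}
The perimeters of $E_j$ are locally bounded, so we can extract the limits $\omega$ and $E$. Let $F\subset\Omega$ have locally finite perimeter, with $E\Delta F\Subset B_R$. Set $\delta_j=\sup_{|x'|\le R+1}|\omega_j-\omega|$ and $G_j=(F-\delta_je_n)\cap\Omega_j$. Since $\Omega_j\cap B_{R+1}\subset\Omega-\delta_je_n$, we have
\[
P_{\Omega_j}(G_j;B_s)\le\pr(F;B_{s+\delta_j})\qquad\text{for }s<R+1.
\]
Moreover, $|(G_j\Delta E_j)\cap(B_{R+1}\setminus B_R)|\to0$. Along a subsequence, for a.e. $s\in(R,R+1)$ the difference of the traces of $G_j$ and $E_j$ tends to $0$ in $L^1(\de B_s)$. Testing \eqref{eq:AM} with $(G_j\cap B_s)\cup(E_j\setminus B_s)$, we find
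\[
\limsup_j\mu_j(B_s)\le\pr(F;B_s)\qquad\text{for a.e. }s\in(R,R+1).
\]
By lower semicontinuity, $E$ is an entire minimizer. The choice $F=E$ shows that $\mu_j\weakto\mu$. As $\mu(\de\Omega)=0$, also $\nu_j\mu_j\weakto\nu\mu$ in the whole of $\R^n$. Then (i) follows from Lemma \ref{lem:dens} and Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}. Spheres are $\mu$-negligible by Theorem \ref{thm:int}, whence (ii). Finally, (iii) is part of Tamanini's interior regularity theorem \cite{Ta}.\footnote{That theorem is stated for a gauge common to the whole sequence, such that $\psi(r)/r$ is non-increasing. Along a subsequence we may take $\psi=(\sum_j\sqrt{\psi_j})^2$ and then replace it by $\sup_{r\le s\le1}(r/s)\psi(s)$. Both operations preserve the summability of $r^{-1}\sqrt{\psi(r)}$.}
\end{proof}

\section{The boundary layer estimate}

Here we bound the amount of perimeter that lies close to $\de\Omega$, and use this bound to attach two measures to $\Gamma$. We fix smooth functions $0\le\chi_t\le1$ such that $\chi_t=1$ on $\{d\le t\}$, $\chi_t=0$ on $\{d\ge2t\}$ and $|\nabla\chi_t|\le C/t$. A \emph{partition at scale $t$} is a smooth partition of unity $\{\varphi_i\}$ of $\R^n$ such that $\varphi_i$ is supported in a ball $B^i=B_{t/2}(y_i)$, $|\nabla\varphi_i|\le C/t$, and the balls $B_t(y_i)$ have overlap bounded by $C$.

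\subsection{Sliding competitors}

\begin{lemma}\label{lem:var}
There is $\lambda_0=\lambda_0(n)>0$ with the following property. Let $B=B_s(y)$ be admissible and $X\in C^1_c(B;\R^n)$.
\begin{itemize}
\item[(i)] If $B\subset\Omega$, then $\left|\int\dv_EX\,d\mu\right|\le C\sqrt{\psi(s)}\,s^{n-1}\|\nabla X\|_\infty$.
\item[(ii)] Let $e$ be such that $\Omega+te\subset\Omega$ for all $t>0$. If $X=-ge$ with $g\ge0$ and $\|\nabla X\|_\infty\le\lambda_0$, then
\[
\mu(\{x:x+X(x)\notin\Omega\})\le2\int\dv_EX\,d\mu+C\int|\nabla X|^2d\mu+C\psi(s)s^{n-1}.
\]
For $e=e_n$, the set on the left contains $\Omega\cap\{(1+L)d\le g\}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\|\nabla X\|_\infty\le\lambda_0$, then $\Phi=\mathrm{Id}+X$ is a diffeomorphism of $B$, whose tangential Jacobian satisfies $J=1+\dv_EX+O(|\nabla X|^2)$ and $J\ge1/2$. In both cases $\Phi^{-1}(\Omega)\subset\Omega$. Hence $F=\Phi(E)\cap\Omega$ is a competitor, and
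\[
\pr(F;B)=\int_{B\cap\Phi^{-1}(\Omega)}J\,d\mu\le\int_BJ\,d\mu-\frac12\,\mu(B\setminus\Phi^{-1}(\Omega)).
\]
Inserting this in \eqref{eq:AM} gives (ii). In case (i), we normalize $\|\nabla X\|_\infty=1$ and use the fields $\pm\lambda X$. We get $\lambda|\int\dv_EX\,d\mu|\le C(\lambda^2+\psi(s))s^{n-1}$, and we let $\lambda\downarrow\sqrt{\psi(s)}$.
\end{proof}

\begin{theorem}[Layer estimate]\label{thm:layer}
If $B_r(x)$ is admissible, then
\begin{equation}\label{eq:layer}
\mu(B_r(x)\cap\{d<t\})\le Ct\,r^{n-2}\qquad\text{for all }t>0.
\end{equation}
For $t\le r$, every $t$-separated subset of $M\cap B_r(x)\cap\{d\le4t\}$ has at most $C(r/t)^{n-2}$ points. In particular, $\Hau^{n-2}(\Gamma\cap B_r(x))\le Cr^{n-2}$.
\end{theorem}

\begin{proof}
The last two statements follow from \eqref{eq:layer}, applied to $B_{2r}(x)$, and from Lemma \ref{lem:dens}. To prove \eqref{eq:layer}, let $x=0$ and $r=1$. Let $\zeta$ be the square of a smooth cutoff function that equals $1$ on $B_1$ and is supported in $B_2$. For $0<t\le1$, the weight $w=\zeta+t^2$ satisfies $t|\nabla\zeta|\le Cw$, and $w(y)\le Cw(z)$ whenever $|y-z|\le2t$. We set
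\[
m(t)=\frac1t\int_{\{d<t\}}\zeta\,d\mu,\qquad\mathcal F(t)=\int\dv_E(-\zeta\chi_te_n)\,d\mu .
\]
Take a partition at scale $t$, keep only the indices $i$ such that $B^i$ meets $M\cap B_2\cap\{d\le4t\}$, and set $w_i=w(y_i)$. For these indices $t^{n-1}\le C\mu(B_t(y_i))$, and $B_t(y_i)\subset B_4\cap\{d<8t\}$. Hence
\begin{equation}\label{eq:count}
\sum_iw_it^{n-1}\le Ct\,\big(m(8t)+t\big).
\end{equation}

\emph{Step 1: the flux $\mathcal F$ is almost conserved.} The gradient of the field $\varphi_i\zeta(\chi_{2t}-\chi_t)e_n$ is bounded by $Cw_i/t$. If the support of this field meets $M$, then $B^i\subset\Omega$. By Lemma \ref{lem:var}(i) and \eqref{eq:count},
\begin{equation}\label{eq:flux}
|\mathcal F(2t)-\mathcal F(t)|\le C\sqrt{\psi(t)}\,\big(m(8t)+t\big).
\end{equation}

\emph{Step 2: the flux controls $m$.} Let $g_i=ct\,\varphi_i\zeta\chi_t/w_i$, with $c$ such that $|\nabla g_i|\le1$, and let $0<\lambda\le\lambda_0$. We apply Lemma \ref{lem:var}(ii) to $-\lambda g_ie_n$, multiply by $w_i$ and sum. By \eqref{eq:count},
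\[
\sum_iw_i\,\mu(\{(1+L)d\le\lambda g_i\}\cap B^i)\le C\lambda t|\mathcal F(t)|+C(\lambda^2+\psi(t))\,t\,\big(m(8t)+t\big).
\]
Let $z\in M$ satisfy $\zeta(z)\ge t^2$ and $d(z)<t$, and choose $i$ with $\varphi_i(z)\ge c$. Then $w_i$ is comparable to $\zeta(z)$, and $g_i(z)\ge ct$. The left-hand side is thus at least $c\int\zeta\,d\mu$, the integral being extended to $\{d<c_1\lambda t,\ \zeta\ge t^2\}$, for a suitable $c_1\in(0,1)$. The set $\{\zeta<t^2\}$ contributes at most $Ct^2$ to $\int\zeta\,d\mu$. Therefore
\begin{equation}\label{eq:step2}
m(c_1\lambda t)\le C|\mathcal F(t)|+C\Big(\lambda+\frac{\psi(t)}{\lambda}\Big)m(8t)+\frac C\lambda .
\end{equation}

\emph{Step 3: absorption.} Let $m_k=\max\{m(2^{-j}):-3\le j\le k\}$, which is finite. Summing \eqref{eq:flux} gives $|\mathcal F(2^{-k})|\le C+C\e_0m_k$. We choose first $\lambda$ small, with $c_1\lambda=2^{-p}$ for an integer $p\ge1$, and then $\e_0$ small. Then \eqref{eq:step2} becomes $m(2^{-k-p})\le C+m_k/2$ for all $k\ge0$. Since $m_p\le C$, we obtain $m_{k+p}\le C+m_{k+p}/2$. So $m_k\le C$ for all $k$, and \eqref{eq:layer} follows.
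\end{proof}

\subsection{Two boundary measures}

\begin{proposition}\label{prop:meas}
There are a $\Lambda^2\R^n$-valued measure $\tau$ and an $\R^n$-valued measure $\beta$ on $U$, with $|\tau|+|\beta|\le C\sigma$, such that
\begin{gather}
\int\nabla\varphi\wedge\nu\,d\mu=\int\varphi\,d\tau\qquad\text{for all }\varphi\in C^1_c(U),\label{eq:tau}\\
\left|\int\dv_EX\,d\mu-\int\langle X,d\beta\rangle\right|\le C\,D(2r)\,r^{n-1}\|\nabla X\|_\infty\label{eq:beta}
\end{gather}
for all admissible balls $B_r(x)$ and all $X\in C^1_c(B_r(x);\R^n)$.
\end{proposition}

\begin{proof}
Set $\tau_t=(\nabla\chi_t\wedge\nu)\,\mu$ and $\beta_t=(\nabla\chi_t-\langle\nabla\chi_t,\nu\rangle\nu)\,\mu$. By \eqref{eq:layer}, their total variation on an admissible ball of radius $r$ is at most $Cr^{n-2}$. Along a sequence of dyadic numbers $t\to0$, they converge weakly to measures $\tau$ and $\beta$. These are concentrated on $\Gamma$ and satisfy the same bound, hence $|\tau|+|\beta|\le C\sigma$.

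In $\Omega$ the measure $\nu\mu$ is a gradient. Thus $\int\nabla((1-\chi_t)\varphi)\wedge\nu\,d\mu=0$, and \eqref{eq:tau} follows by letting $t\to0$. Similarly, the difference in \eqref{eq:beta} is the limit of $\int\dv_E((1-\chi_t)X)\,d\mu$. Let $t_0\in(r/2,r]$ be dyadic, and write
\[
1-\chi_t=(1-\chi_{t_0})+\sum_s(\chi_{2s}-\chi_s),
\]
where $s$ ranges over the dyadic numbers in $[t,t_0)$. We split $(\chi_{2s}-\chi_s)X$ by a partition at scale $s$. By Theorem \ref{thm:layer}, at most $C(r/s)^{n-2}$ pieces have support meeting $M$. Each of them has gradient bounded by $C(r/s)\|\nabla X\|_\infty$. By Lemma \ref{lem:var}(i), their total contribution is at most $C\sqrt{\psi(s)}\,r^{n-1}\|\nabla X\|_\infty$. The term $(1-\chi_{t_0})X$ is treated in the same way, and summing over $s$ gives \eqref{eq:beta}.
\end{proof}

Up to the Hodge star and a sign, $\tau$ is $\de T_E$. By Theorem \ref{thm:BR}, $\de T_E$ is therefore integer rectifiable. We also note that, by \eqref{eq:tau}, $\tau_j\weakto\tau$ in the situation of Lemma \ref{lem:comp}.

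\subsection{Touching points}
A priori, $M$ may touch $\de\Omega$ without ending there. The next lemma shows that this can only happen on a small set.

\begin{lemma}\label{lem:touch}
Let $E$ be an entire minimizer. Then $T_E$ is area-minimizing in $\R^n$. Moreover, if $V$ is open and $|\tau|(V)=0$, the following hold.
\begin{itemize}
\item[(i)] If $B_{2r}(x)\subset V$, then $\mu(B_r(x)\cap\{d<t\})\le Ct^2r^{n-3}$ for all $t>0$. In particular, $\Hau^{n-2}(\Gamma\cap V)=0$.
\item[(ii)] If $n=3$, then $\Gamma\cap V=\emptyset$.
\item[(iii)] If $V=\R^n$, then $\mu$ is the full perimeter measure of either $E$ or $\Omega\setminus E$, and this set minimizes the perimeter in $\R^n$.
\end{itemize}
\end{lemma}

\begin{proof}
An integral $(n-1)$-cycle supported in a ball $B$ is the boundary of an integer-valued function $f\in BV$ with support in $B$. The mass in $B$ of the sum of $T_E$ and this cycle is at least
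\[
|D(\mathbf 1_E+f)|(B\cap\Omega)\ge\pr(\{\mathbf 1_E+f\ge1\};B)\ge\mu(B),
\]
by the coarea formula and the minimality of $E$. So $T_E$ is area-minimizing. As it has no boundary in $V$, it is stationary there. Lemma \ref{lem:var}(ii) then gives
\begin{equation}\label{eq:cap}
\mu(\{0<(1+L)d\le g\})\le C\int|\nabla g|^2\,d\mu
\end{equation}
for all $g\ge0$ supported in a ball contained in $V$, with $|\nabla g|\le\lambda_0$.

For $t\le cr$, the inequality in (i) follows by taking $g$ equal to $(1+L)t$ times a cutoff function; for larger $t$ it follows from Lemma \ref{lem:dens}. By the same lemma, a $t$-separated subset of $\Gamma\cap B_{r/2}(x)$ has $O(t^{3-n})$ points, so that $\Hau^{n-2}(\Gamma\cap V)=0$.

For (ii), let $x\in\Gamma$ and $B_r(x)\Subset V$. We take as $g$ a smooth approximation of the function that equals $(1+L)t$ on $B_t(x)$, vanishes outside $B_r(x)$, and is affine in $\log|y-x|$ in between. Then \eqref{eq:cap} and Lemma \ref{lem:dens} give $ct^2\le Ct^2/\log(r/t)$, which is false for small $t$.

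Finally, if $\tau=0$, then by \eqref{eq:wet} the set $\Sigma_E$ is null or has full measure in $\de\Omega$. Thus $T_E=\de\cur{E}$ or $T_E=-\de\cur{\Omega\setminus E}$, which proves (iii).
\end{proof}

\section{Blow-up limits are half-hyperplanes}

We now prove the first main result. It rests on the following rigidity property, in which $\Omega$ is not assumed to be a cone.

\begin{proposition}\label{prop:rigid}
Let $E$ be an entire minimizer, with $\tau\ne0$ and $\tau=\xi|\tau|$ for a constant $2$-vector $\xi$. Then $M$ is a half-hyperplane $H$, whose boundary $\ell$ is contained in $\de\Omega$. Moreover $\mu=\Hau^{n-1}\restrict H$, $\nu$ is constant, and $|\tau|=\Hau^{n-2}\restrict\ell$.
\end{proposition}

\begin{proof}
The current $\de T_E$ is an integer rectifiable cycle with constant orientation. Being a cycle, it is invariant under translations along its tangent plane. Since $|\tau|(B_R)\le CR^{n-2}$ for all $R$, we get $\de T_E=\sum_{i=1}^k\theta_i\cur{\ell_i}$. Here the $\theta_i$ are positive integers, and the $\ell_i\subset\de\Omega$ are distinct, parallel and equally oriented $(n-2)$-planes. By \eqref{eq:wet}, the characteristic function of $\pi(\Sigma_E)$ is then a monotone function of one variable, with total jump $\sum_i\theta_i$. Hence $\de T_E=\cur{\ell}$ for a single plane $\ell$, and we may assume that $0\in\ell$.

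Radial deformations preserve $\ell$, and $T_E$ is area-minimizing. So the classical monotonicity identity holds: the ratio $r^{1-n}\mu(B_r)$ is non-decreasing, and it is constant only if $T_E$ is a cone. By Lemma \ref{lem:comp}, for some $R_j\to\infty$ the sets $E/R_j$ converge to an entire minimizer $E_\infty$, relative to a limit of the domains $\Omega/R_j$. We have $\de T_{E_\infty}=\cur{\ell}$, and the density ratio of $T_{E_\infty}$ at $0$ is constantly equal to $\lim_{r\to\infty}r^{1-n}\mu(B_r)$.

Both $T_E$ and $T_{E_\infty}$ are interfaces of sets, so they have multiplicity one. This excludes the second alternative in Theorem \ref{thm:HS}, and both currents have density $1/2$ at $0$. Consequently $r^{1-n}\mu(B_r)$ has the same limit at $0$ and at infinity. Hence $T_E$ is a cone. Since it is a smooth hypersurface with boundary near its vertex, it is a half-hyperplane.
\end{proof}

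For $x\in\de\Omega$, the \emph{Clarke normal cone} $N_\Omega(x)$ is the closed convex cone generated by the limits, as $y\to x$, of the outer normals to $\Omega$ at the differentiability points $y$ of $\de\Omega$.

\begin{theorem}[Structure of the free boundary]\label{thm:structure}
Let $E$ be a $\psi$-minimizer in $U$. Then $\Gamma$ is countably $(n-2)$-rectifiable. The set $\pi(\Sigma_E)$ has locally finite perimeter in $\pi(\de\Omega\cap U)$, and its reduced boundary coincides with $\pi(\Gamma)$ up to an $\Hau^{n-2}$-null set. For $\Hau^{n-2}$-almost every $x\in\Gamma$ there are orthogonal unit vectors $\nu(x),\eta(x)$ such that, setting
\[
H_x=\{y:\ \langle y,\nu(x)\rangle=0,\ \langle y,\eta(x)\rangle\le0\},
\]
the following properties hold.
\begin{itemize}
\item[(i)] As $r\to0$, the sets $(M-x)/r$ converge to $H_x$, the relative perimeter measures of $(E-x)/r$ converge to $\Hau^{n-1}\restrict H_x$, and $r^{1-n}\int_{B_r(x)}|\nu-\nu(x)|^2d\mu\to0$. In particular, $\mu$ has density $1/2$ at $x$.
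\item[(ii)] The boundary of $H_x$ is the approximate tangent plane to $\Gamma$ at $x$. Moreover, $\tau=(\eta\wedge\nu)\,\sigma$ and $\beta=\eta\,\sigma$.
\item[(iii)] {\rm(Young's law)} $\eta(x)\in N_\Omega(x)$. If $\omega$ is differentiable at $x'$, then $\eta(x)$ is the outer normal to $\Omega$ at $x$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:layer}, $\sigma$ is a Radon measure. Write $\tau=\xi\sigma$ and $\beta=\eta\sigma$. Almost every $x\in\Gamma$ is a Lebesgue point of $\xi$ and $\eta$ with respect to $\sigma$, and satisfies $\limsup_{r\to0}r^{2-n}\sigma(B_r(x))>0$ (see \cite[Section 3]{Si83}). Fix such a point and a sequence $r_j\to0$.

Up to subsequences, $(E-x)/r_j$ converges as in Lemma \ref{lem:comp} to an entire minimizer $E_\infty\subset\Omega_\infty$, and the measures $r_j^{2-n}\sigma(x+r_j\,\cdot)$ converge to a measure $\bar\sigma$. This measure is concentrated on $\Gamma_\infty$, and $\bar\sigma(B_s(y))\le Cs^{n-2}$ for all balls. Therefore $\bar\sigma\le C\Hau^{n-2}\restrict\Gamma_\infty$. Passing to the limit in \eqref{eq:tau} and \eqref{eq:beta}, we obtain
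\begin{equation}\label{eq:limit}
\tau_\infty=\xi(x)\,\bar\sigma,\qquad\int\dv_{E_\infty}X\,d\mu_\infty=\int\langle X,\eta(x)\rangle\,d\bar\sigma\quad\text{for all }X\in C^1_c .
\end{equation}

We can choose $r_j$ in such a way that $\bar\sigma\neq0$, and then $\Hau^{n-2}(\Gamma_\infty)>0$. By Lemma \ref{lem:touch}(i) we must have $\tau_\infty\ne0$, that is, $\xi(x)\ne0$. Thus $\sigma\ll|\tau|$. Since $\de T_E$ is rectifiable, so is $\Gamma$.

We may now assume that $\Gamma$ has an approximate tangent plane $\ell$ at $x$, so that $\bar\sigma=\Hau^{n-2}\restrict\ell$ for every sequence $r_j$. By Proposition \ref{prop:rigid}, $M_\infty$ is a half-hyperplane with boundary $\ell$ and constant normal $\nu_\infty$. The divergence theorem on $M_\infty$ and \eqref{eq:limit} show that its outer conormal is $\eta(x)$, and that $\xi(x)=\eta(x)\wedge\nu_\infty$. Hence $M_\infty$ and $\nu_\infty=:\nu(x)$ do not depend on the sequence. This proves (i) and (ii). As $|\tau|=\sigma$, the statement about $\Sigma_E$ follows from \eqref{eq:wet}.

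It remains to prove (iii). Let $e$ satisfy $\Omega_\infty+te\subset\Omega_\infty$ for all $t>0$. We apply Lemma \ref{lem:var}(ii) to $E_\infty$ and $X=-\lambda ge$, with $g\ge0$, and let $\lambda\to0$. By \eqref{eq:limit} we get $\langle\eta(x),e\rangle\le0$. If $\omega$ is differentiable at $x'$, then $\Omega_\infty$ is a half-space, and this identifies $\eta(x)$ with its outer normal. In general, the polar cone of $N_\Omega(x)$ contains $e_n$ in its interior. If $e$ is any vector in this interior, then $\de_e\mathbf 1_\Omega\ge0$ near $x$, and so $\Omega_\infty+te\subset\Omega_\infty$. Therefore $\eta(x)$ belongs to the bipolar of $N_\Omega(x)$, which is $N_\Omega(x)$.
\end{proof}

\begin{remark}
For a minimizer, \eqref{eq:beta} reads $\int\dv_EX\,d\mu=\int_\Gamma\langle X,\eta\rangle\,d\Hau^{n-2}$. Testing it with radial fields centered at any point of $U$, say $0$, we obtain
\[
\frac{\mu(B_{r_2})}{r_2^{n-1}}-\frac{\mu(B_{r_1})}{r_1^{n-1}}=\int_{B_{r_2}\setminus B_{r_1}}\frac{\langle y,\nu\rangle^2}{|y|^{n+1}}\,d\mu-\int_{r_1}^{r_2}\frac1{s^n}\int_{\Gamma\cap B_s}\langle y,\eta\rangle\,d\Hau^{n-2}\,ds .
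\]
The last term is the exact defect of monotonicity in a Lipschitz domain.
\end{remark}

\section{The square function estimate}

This section is devoted to the proof of \eqref{eq:introsq} and \eqref{eq:introA}. For a Borel set $V$ we define
\[
S(r;V)=\frac1r\int_{V\cap\{d<r\}}\Exc(x,r)\,d\mu(x).
\]
By \eqref{eq:layer}, $S(r;B_R(x))\le CR^{n-2}$ if $B_R(x)$ is admissible and $r\le8R$. We have to show that these quantities are summable over dyadic scales.

\subsection{Oscillation of the orientation}
Let $k_s=\mathbf 1_{B_s}/|B_s|$ and $\Theta_s=k_s*k_{s/2}*k_{s/4}*\cdots$. Then $\Theta_s$ is an even probability density supported in $\overline{B_{2s}}$, and $\Theta_{2s}=k_{2s}*\Theta_s$. Setting $f_s=\tau*\Theta_s$, for a ball $B$ we define
\[
\Osc(B;s)=\int_B|f_s|\,dy-\left|\int_Bf_s\,dy\right|=\min_{|\xi|=1}\int_B\big(|f_s|-\langle\xi,f_s\rangle\big)\,dy .
\]
The second expression shows that $\Osc(B;s)$ increases with $B$. For an integer $N\ge1$ we write $\Osc^N(x,r)=\Osc(B_{2^Nr}(x);2^{-N}r)$. This quantity scales like $r^{n-2}$.

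\begin{lemma}\label{lem:pack}
Let $B_2$ be admissible. For $k\ge N+3$, let $Y_k$ be a $2^{-k}$-separated subset of $B_{3/2}$. Then
\[
\sum_{k\ge N+3}\ \sum_{x\in Y_k}\Osc^N(x,2^{-k})\le C(n,L,N).
\]
\end{lemma}

\begin{proof}
The sum does not change if we replace $\tau$ by $\tau\restrict B_2$. Then $I(s)=\|f_s\|_{L^1(\R^n)}\le C$. If $s<R$ are dyadic, $f_R$ is the convolution of $f_s*k_R$ with a probability measure. Hence $I(R)\le\|f_s*k_R\|_{L^1}\le I(s)$, and
\[
\int_{\R^n}\Osc(B_R(y);s)\,dy=|B_R|\big(I(s)-\|f_s*k_R\|_{L^1}\big)\le|B_R|\big(I(s)-I(R)\big).
\]
Let $r=2^{-k}$, $R=2^{N+1}r$ and $s=2^{-N}r$. For $x\in Y_k$ and $y\in B_{r/2}(x)$ we have $\Osc^N(x,r)\le\Osc(B_R(y);s)$, and the balls $B_{r/2}(x)$ are disjoint. Thus
\[
\sum_{x\in Y_k}\Osc^N(x,2^{-k})\le C2^{nN}\big(I(2^{-k-N})-I(2^{N+1-k})\big).
\]
The sum of the right-hand side over $k$ is telescopic.
\end{proof}

\begin{lemma}\label{lem:osc}
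In the situation of Lemma \ref{lem:comp}, assume that $R_j=2^{j+1}$ and $O_j:=\Osc^j_j(0,1)\to0$. Let $f^j=\tau_j*\Theta_{2^{-j}}$. Then there are unit $2$-vectors $\xi_j$ such that, for every $R$ and for $j$ large,
\begin{equation}\label{eq:oscL1}
\int_{B_R}\big|f^j-\xi_j|f^j|\big|\,dy\le C(n,L,R)\sqrt{O_j}.
\end{equation}
Moreover $|f^j|\,dy\weakto|\tau|$, and either $\tau=0$ or the conclusion of Proposition \ref{prop:rigid} holds.
\end{lemma}

\begin{proof}
Let $\xi_j$ attain the minimum in the definition of $O_j$. We have $\big|f^j-\xi_j|f^j|\big|^2=2|f^j|\,(|f^j|-\langle\xi_j,f^j\rangle)$, so \eqref{eq:oscL1} follows from the Cauchy--Schwarz inequality and the bound on $|\tau_j|$. Since $f^j\,dy\weakto\tau$, every limit $\xi$ of $\xi_j$ satisfies $\tau=\xi|\tau|$, and $|f^j|\,dy\weakto|\tau|$.
\end{proof}

\subsection{Improvement of the excess}
The next lemma bounds the excess at one scale by the oscillation, plus a small multiple of the excess at both larger and smaller scales. The smaller scales serve to prevent the concentration of excess along $\de\Omega$.

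\begin{lemma}\label{lem:decay}
For every $\delta\in(0,1)$ there are integers $p,N\ge3$, depending only on $n,L,\delta$, with the following property. Let $E$ be a $\psi$-minimizer in $B_{2^{N+1}}$, with $D(2^{N+1})\le2^{-N}$, $0\in M$ and $d(0)<1$. Then
\begin{equation}\label{eq:decay}
S(2^{-p};B_1)\le\delta\Big(\Exc(0,4)+\sum_{l=0}^N2^{-l/2}S(2^{1-l};B_4)\Big)+N\big(\Osc^N(0,1)+\psi(4)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=2^{-p}\le1/8$, to be chosen. Suppose that, for every large $j$, \eqref{eq:decay} fails with $N=j$ for some pair $(\Omega_j,E_j)$. Let $\e_j=\Exc_j(0,4)$, attained at the unit vector $a_j$, and let $Q_j$ be the sum in \eqref{eq:decay}. We denote by $C'$ constants that may also depend on $\theta$ and $\delta$. Since $S_j(\theta;B_1)\le C'\e_j$, we have $\e_j>0$ and
\begin{equation}\label{eq:neg}
S_j(\theta;B_1)>\delta\e_j,\qquad Q_j\le C'\e_j,\qquad O_j+\psi_j(4)\le C'\e_j/j .
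\end{equation}
We pass to a subsequence as in Lemmas \ref{lem:comp} and \ref{lem:osc}, and call $E$ the limit. We will show that, along a further subsequence,
\begin{equation}\label{eq:goal}
\limsup_jS_j(\theta;B_1)/\e_j\le C_0\theta,
\end{equation}
with $C_0=C_0(n,L)$. This contradicts \eqref{eq:neg} if $\theta<\delta/C_0$.

Assume first that $\Exc(0,4)=\lim_j\e_j>0$. Then $M$ is not a half-hyperplane, so $\tau=0$. By Lemma \ref{lem:touch}(iii), $M$ is a perimeter-minimizing boundary in $\R^n$. We have $\Exc(x,\theta)\le C\Exc(0,4)$ for all $x\in M\cap\overline{B_1}$. Indeed, this follows from Theorem \ref{thm:int}(i) if $\Exc(0,4)$ is small, and from the bound $\Exc(x,\theta)\le C$ otherwise. Moreover $\mu(\overline{B_1}\cap\{d\le\theta\})\le C\theta^2$ by Lemma \ref{lem:touch}(i). Together with Lemma \ref{lem:comp}, these two facts give \eqref{eq:goal}.

From now on we assume that $\e_j\to0$ and $a_j\to a$, so that $\nu=a$ on $M\cap B_4$. Let $\Pi=a^\perp$. Then $M\cap B_4=H\cap B_4$, where either $H$ is a half-hyperplane of $\Pi$ with boundary $\ell\subset\de\Omega$, or $\tau=0$ and $H=\Pi$. In the latter case we set $\ell=\emptyset$. Let
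\[
H^\circ=(H\setminus\ell)\cap B_4,\qquad w_j=\frac{\nu_j-a_j}{\sqrt{\e_j}},
\]
and note that $\int_{B_4}|w_j|^2d\mu_j=4^{n-1}$.

\emph{Step 1: non-concentration.} We claim that, for $\kappa=2^{-i}$ and $0\le i\le j$,
\begin{equation}\label{eq:nonconc}
\int_{B_2\cap\{d_j<\kappa/2\}}|w_j|^2\,d\mu_j\le C'(i+1)\sqrt\kappa .
\end{equation}
We omit the index $j$ from $\mu,\nu,d,\Exc$ and $S$. Let $x\in M_j\cap B_3$. By Lemma \ref{lem:dens}, the squared distance between optimal vectors for $\Exc(x,r/2)$ and $\Exc(x,r)$ is at most $C\Exc(x,r)$. The squared distance between $a_j$ and an optimal vector for $\Exc(x,1)$ is at most $C\e_j$. Therefore
\begin{equation}\label{eq:chain}
\kappa^{1-n}\int_{B_\kappa(x)}|\nu-a_j|^2d\mu\le C(i+1)\Big(\e_j+\sum_{l=0}^i\Exc(x,2^{-l})\Big).
\end{equation}
Let $\kappa\le r\le1$. We have $\Exc(x,r)\le Cr^{1-n}\int_{B_r(x)}\Exc(y,2r)\,d\mu(y)$. If $d(x)<\kappa$, then $B_r(x)\subset B_4\cap\{d<2r\}$. Fubini's theorem and \eqref{eq:layer} give
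\[
\int_{B_3\cap\{d<\kappa\}}\Exc(x,r)\,d\mu(x)\le C\,\frac\kappa r\int_{B_4\cap\{d<2r\}}\Exc(y,2r)\,d\mu(y)\le C\kappa\,S(2r;B_4).
\]
We now integrate \eqref{eq:chain} over $B_3\cap\{d<\kappa\}$ with respect to $\mu$. By Lemma \ref{lem:dens}, the integral of the left-hand side is at least $c\int_{B_2\cap\{d<\kappa/2\}}|\nu-a_j|^2d\mu$. That of the right-hand side is at most $C(i+1)\kappa(\e_j+\kappa^{-1/2}Q_j)$. The claim follows from \eqref{eq:neg}.

\emph{Step 2: linearization.} We identify $a_j^\perp$ with $\Pi$ through rotations that converge to the identity. Let $\Delta\Subset H^\circ\cap\Omega$ be a small disk. By Lemma \ref{lem:comp}(iii), near $\Delta$ the set $M_j$ is the graph of a function $u_j\to0$ in $C^1(\Delta)$. Let $h_j=(u_j-\bar u_j)/\sqrt{\e_j}$, where $\bar u_j$ is the mean of $u_j$. Then $w_j=-\nabla h_j+o(|\nabla h_j|)$ on this graph, and up to subsequences $h_j\weakto h$ in $W^{1,2}(\Delta)$.

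If $\tilde h_j=h_j$ near $\de\Delta$ and $\sqrt{\e_j}\,\tilde h_j\to0$ in $C^1$, then \eqref{eq:AM} and $\psi_j(4)=o(\e_j)$ yield
\[
\int_\Delta|\nabla h_j|^2\le(1+o(1))\int_\Delta|\nabla\tilde h_j|^2+o(1).
\]
The choice $\tilde h_j=h_j+\varphi$, with $\varphi\in C^\infty_c(\Delta)$, shows that $h$ is harmonic. The choice $\tilde h_j=h_j+\varphi(h-h_j)$, with $0\le\varphi\le1$, gives $\limsup_j\int\varphi|\nabla h_j|^2\le\int\varphi|\nabla h|^2$. So the convergence is locally strong.

By a diagonal argument, we obtain a field $w:H^\circ\cap\Omega\to\Pi$, locally equal to $-\nabla h$, with $\int|w|^2\le4^{n-1}$. Recall that $\Hau^{n-1}(H^\circ\setminus\Omega)=0$. Thanks to \eqref{eq:nonconc}, for all $\varphi\in C_c(B_2)$ we have
\begin{equation}\label{eq:strong}
\int\varphi\,w_j\,d\mu_j\to\int_H\varphi\,w,\qquad\int\varphi\,|w_j|^2\,d\mu_j\to\int_H\varphi\,|w|^2 .
\end{equation}

\emph{Step 3: the touching set is removable.} The divergence and the curl of $w$ vanish in $H^\circ\cap\Omega$. Let $\varphi\in C^\infty_c(H^\circ)$. By Lemma \ref{lem:touch}(i), the integrals $\int_{\spt\varphi}|\nabla\chi_t|^2\,d\Hau^{n-1}$ are bounded as $t\to0$. Hence
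\[
\int_H|\varphi|\,|w|\,|\nabla\chi_t|\le C(\varphi)\,\|w\|_{L^2(H^\circ\cap\{d\le2t\})}\to0 .
\]
Testing the equations with $(1-\chi_t)\varphi$, we see that they hold in the whole of $H^\circ$. As $H^\circ$ is convex, $w=\nabla u$ for a harmonic function $u\in W^{1,2}(H^\circ)$.

\emph{Step 4: the boundary condition.} Assume that $\ell\cap B_{3/2}\neq\emptyset$. Let $\varphi\in C^\infty_c(B_2)$ and $\varphi^j=\varphi*\Theta_{2^{-j}}$. By \eqref{eq:tau}, \eqref{eq:oscL1} and \eqref{eq:neg},
\[
\int\nabla\varphi^j\wedge\nu_j\,d\mu_j=\int\varphi f^j\,dy=\xi_j\int\varphi\,|f^j|\,dy+o(\sqrt{\e_j}).
\]
Let $P_j$ be the orthogonal projection onto $\Lambda^2(a_j^\perp)$. It annihilates $\nabla\varphi^j\wedge a_j$, so that
\[
\int P_j(\nabla\varphi^j\wedge w_j)\,d\mu_j=\frac{P_j\xi_j}{\sqrt{\e_j}}\int\varphi\,|f^j|\,dy+o(1).
\]
The left-hand side converges by \eqref{eq:strong}, and $\int\varphi|f^j|\,dy\to\int_\ell\varphi$. Using one test function with $\int_\ell\varphi=1$ and $|\nabla\varphi|\le C$, we see that $P_j\xi_j/\sqrt{\e_j}$ converges to some $\gamma\in\Lambda^2\Pi$ with $|\gamma|\le C$. Then
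\[
\int_H\nabla^\Pi\varphi\wedge\nabla u=\gamma\int_\ell\varphi\qquad\text{for all }\varphi\in C^\infty_c(B_2).
\]
Let $v$ be the inner conormal of $H$, and let $e$ be a unit vector parallel to $\ell$. Integrating by parts the component along $e\wedge v$, we obtain $-\int_\ell u\,\de_e\varphi=\langle\gamma,e\wedge v\rangle\int_\ell\varphi$. So the trace of $u$ on $\ell\cap B_2$ is affine, with gradient bounded by $C$.

\emph{Step 5: conclusion.} We have $|\nabla w|\le C$ on $H\cap B_{5/4}$. At distance at least $1/8$ from $\ell$, this is an interior estimate for harmonic functions. Closer to $\ell$, it follows from Step 4, by subtracting an affine function from $u$ and reflecting oddly.

Let $x_j\in M_j\cap B_1$ converge to $x$, and set $b_j=a_j+\sqrt{\e_j}\,w(x)$. Since $|\nu_j-b_j/|b_j||\le2|\nu_j-b_j|$, we infer from \eqref{eq:strong} that
\[
\limsup_j\frac{\Exc_j(x_j,\theta)}{\e_j}\le4\theta^{1-n}\int_{H\cap B_{2\theta}(x)}|w-w(x)|^2\le C\theta^2 .
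\]
By \eqref{eq:layer}, $S_j(\theta;B_1)\le C\sup_{x\in M_j\cap B_1}\Exc_j(x,\theta)$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{The main estimate}

\begin{theorem}[Square function estimate]\label{thm:square}
Let $E$ be a $\psi$-minimizer, and let $B_R(x_0)$ be admissible, with $x_0\in\de\Omega$. Then
\[
\int_0^R\int_{B_R(x_0)\cap\{d<r\}}\Exc(x,r)\,d\mu(x)\,\frac{dr}{r^2}\le CR^{n-2}.
\]
If $E$ is a minimizer, then also $\int_{B_R(x_0)}|A|^2\,\dist(x,\de\Omega)\,d\mu(x)\le CR^{n-2}$.
\end{theorem}

\begin{proof}
We may assume that $x_0=0$ and $R=1$. Let $0\le\zeta\le1$ be a smooth cutoff function, equal to $1$ on $B_1$ and supported in $B_{3/2}$. We set
\[
S_k=2^k\int_{\{d<2^{-k}\}}\zeta(x)\Exc(x,2^{-k})\,d\mu(x),
\]
so that $S_k\le C$ for $k\ge0$. For the first estimate it is enough to bound $\sum_kS_k$.

Let $p,N$ be given by Lemma \ref{lem:decay}, for a number $\delta=\delta(n,L)$ chosen below, and let $\e_0\le2^{-N}$. For $k\ge N+3$ and $r=2^{-k}$, let $Y_k$ be a maximal $r$-separated subset of $M\cap B_{3/2}\cap\{d<r\}$. It has at most $Cr^{2-n}$ points. For $x\in Y_k$ we have $r^{n-2}\Exc(x,4r)\le CS(8r;B_r(x))$. Thus the rescaled form of \eqref{eq:decay} gives
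\[
S(2^{-p}r;B_r(x))\le C\delta\sum_{l=-2}^N2^{-l/2}S(2^{1-l}r;B_{4r}(x))+N\big(\Osc^N(x,r)+\psi(4r)r^{n-2}\big).
\]
We multiply by $\zeta(x)$ and sum over $Y_k$. The balls $B_r(x)$ cover $M\cap B_{3/2}\cap\{d<r\}$, and the balls $B_{4r}(x)$ have bounded overlap. On each of them $\zeta$ oscillates by at most $Cr$, and each of the terms $S$ above is at most $Cr^{n-2}$. Therefore
\[
S_{k+p}\le C_1\delta\sum_{l=-2}^N2^{-l/2}S_{k+l-1}+CN\Big(\sum_{x\in Y_k}\Osc^N(x,2^{-k})+\psi(2^{2-k})+2^{-k}\Big),
\]
where $C_1$ does not depend on $\delta$. We fix $\delta$ so that $C_1\delta\sum_{l\ge-2}2^{-l/2}\le1/2$, and sum over $N+3\le k\le m$. The last term has a bounded sum, by Lemma \ref{lem:pack}. The shifts of the index produce a bounded number of bounded terms. We obtain
\[
\sum_{k=0}^mS_k\le\frac12\sum_{k=0}^mS_k+C,
\]
with $C$ independent of $m$, and the first estimate follows.

Now let $E$ be a minimizer and $r\le1$. If $x\in M$ and $d(x)>r/2$, Theorem \ref{thm:int}(ii) gives $\int_{B_{r/4}(x)}|A|^2d\mu\le Cr^{n-3}\Exc(x,4r)$. We integrate this over $B_2\cap\{r/2<d<4r\}$. By Fubini's theorem and Lemma \ref{lem:dens},
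\[
\int_{B_1\cap\{r\le d<2r\}}|A|^2\,d(x)\,d\mu(x)\le CS(4r;B_2).
\]
It remains to sum over dyadic $r$, using the first estimate in $B_2$.
\end{proof}

\subsection{Uniform rectifiability in dimension three}
For $n=3$ and $x\in\Gamma$, let
\[
b(x,r)=\frac1r\inf_\ell\max\Big\{\sup_{\Gamma\cap B_r(x)}\dist(\cdot,\ell),\ \sup_{\ell\cap B_r(x)}\dist(\cdot,\Gamma)\Big\},
\]
where the infimum is taken over all lines.

\begin{corollary}\label{cor:UR}
Let $n=3$, and let $B$ be an admissible ball. For every $\e>0$ there is a constant $C_\e$, depending also on $L$, $\psi$ and $B$, such that for all $B_R(x_0)\subset B$ with $x_0\in\Gamma$
\[
cR\le\Hau^1(\Gamma\cap B_R(x_0))\le CR,\qquad\int_{\Gamma\cap B_R(x_0)}\int_0^R\mathbf 1_{\{b(x,r)>\e\}}\,\frac{dr}r\,d\Hau^1(x)\le C_\e R .
\]
\end{corollary}

These two properties are Ahlfors regularity and the bilateral weak geometric lemma, which together characterize uniformly rectifiable sets \cite[Theorem I.2.4]{DS}.

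\begin{proof}
Recall that $|\tau|=\sigma$. Suppose that the lower bound fails for every choice of $c$, $K$ and $\e_0$. Then Lemma \ref{lem:comp} produces an entire minimizer with $0\in\Gamma$ and $|\tau|(B_1)=0$, against Lemma \ref{lem:touch}(ii).

Next we claim that, for some $N=N(L,\e)$, the conditions $x\in\Gamma$, $B_{2^{N+1}r}(x)\subset U$, $D(2^{N+1}r)\le2^{-N}$ and $\Osc^N(x,r)\le r/N$ imply $b(x,2r)\le\e/4$. Otherwise, we rescale a sequence of counterexamples and apply Lemma \ref{lem:osc}. By Lemma \ref{lem:touch}(ii), the limit satisfies $0\in\Gamma=\spt\tau$, so $\Gamma$ is a line $\ell$. The limit points of $\Gamma_j$ lie in $\ell$. Conversely, every point of $\ell$ is a limit of points of $\Gamma_j$, because $\tau_j\weakto\tau$. Hence $b_j(0,2)\to0$, a contradiction.

If $b(x,2r)\le\e/4$, then $b(y,s)\le\e$ for $y\in\Gamma\cap B_r(x)$ and $r/2\le s\le r$. Let $r=2^{-k}R$, and let $Y_k$ be a maximal $r$-separated subset of $\Gamma\cap B_R(x_0)$. Apart from a number of values of $k$ bounded in terms of $N$, $\psi$ and $B$, the claim shows that the radii in $[r/2,r]$ contribute at most $CN\sum_{x\in Y_k}\Osc^N(x,r)$ to the double integral. Each of the remaining values contributes at most $CR$. We conclude by Lemma \ref{lem:pack}.
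\end{proof}

\section{Partial regularity fails in Lipschitz domains}

In this last section we pin an interface along a reentrant edge and pierce it with thin spikes, which accumulate on a fat Cantor set.

\begin{theorem}\label{thm:example}
For every $n\ge3$ there exist a Lipschitz epigraph $\Omega\subset\R^n$, a minimizer $E$ in a ball, and a compact set $Z\subset\Gamma$ with $\Hau^{n-2}(Z)>0$, such that every neighborhood of every point of $Z$ contains a loop of $M$ that is not contractible in $M$. In particular, $M$ is not a topological manifold, with or without boundary, near any point of $Z$.
\end{theorem}

\begin{proof}
It is enough to treat $n=3$. Indeed, by slicing, the product of a minimizer with $\R^{n-3}$ is a minimizer, and our loops will be non-contractible in the whole interface. In this proof $C$ and $c$ are absolute constants, and we set $t=x_1+|x_3|$ and $W=\{t>0\}$. The set $W$ is a wedge with opening $3\pi/2$, whose edge is the $x_2$-axis.

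Let $Z$ be a Cantor set of positive length in $\{0\}\times[0,1]\times\{0\}$. For $i\ge1$, let $q_i=(0,y_i,0)$ and $d_i$ be the midpoints and the half-lengths of its gaps, and let $r_i=2^{-i}d_i$. Every point of $Z$ is an accumulation point of the $q_i$.

\emph{Step 1: a barrier.} For $w=(t,y)$ with $t\ge0$, let $R=\sqrt{1+|w|^2}$ and $F=12t/R-t^2/R^2$. A direct computation gives
\[
\Delta(t/R)\le-tR^{-3},\qquad\Delta(t^2/R^2)\ge2R^{-2}-12tR^{-3}.
\]
Hence $\Delta F\le-2R^{-2}$. Moreover $0\le F\le12t/R$, $|\nabla F|\le C/R$ and $|\nabla^2F|\le C/R^2$. We fix $c_0\in(0,1)$ and a smooth function $0\le\chi\le c_0$, supported in the unit disk, such that $\chi=c_0$ for $|w|\le1/2$ and $|\Delta\chi|\le1/2$. Then $\Delta(F+\chi)\le-R^{-2}$. For $0<\e\le10^{-4}$ and $w_i=(0,y_i)$, we define
\[
f(w)=\e\sum_ir_i\,(F+\chi)\Big(\frac{w-w_i}{r_i}\Big),\qquad f_i(w)=f(w)-\e r_i\,\chi\Big(\frac{w-w_i}{r_i}\Big).
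\]
These functions are smooth for $t>0$. Let $R_i=R((w-w_i)/r_i)$. The disks $\{|w-w_i|<d_i\}$ are disjoint, and $1/R_i\le2^{-i}$ outside the $i$-th one. Thus $\sum_i1/R_i\le2$. In particular, the terms containing $F$ contribute at most $24\e t$ to $f$. If $g$ is $f$ or one of the $f_i$, and $\Lambda=\e\sum_kr_k^{-1}R_k^{-2}$, we have
\[
|\nabla g|\le C\e,\qquad\Delta g\le-\Lambda,\qquad|\nabla^2g|\le C\Lambda .
\]
On $W\cap\{x_3>0\}$, let $\Phi=x_3-g(x_1+x_3,x_2)$ and $X=\nabla\Phi/|\nabla\Phi|$. Then $X=e_3+O(\e)$ and $\dv X=-\Delta g+O(\e|\nabla^2g|)$. We fix $\e$ so small that
\begin{equation}\label{eq:calib}
\dv X\ge\Lambda/2>0,\qquad\langle X,\nabla t\rangle>0 .
\end{equation}

\emph{Step 2: the domain and the minimizer.} Let $e=(2,0,1)$ and $s_i=c_0\e r_i/4$. Let $\cK_i$ be the closed circular cone with vertex $q_i+s_i(3,0,1)$, direction $-e$ and half-aperture $\gamma$, with $\gamma$ small. Its axis crosses $\{x_3=0\}$ at $q_i+s_i(1,0,0)$ and leaves $W$ at $q_i+s_i(-1,0,-1)$. Therefore
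\[
\cK_i\cap W\subset B_{4s_i}(q_i),\qquad\Hau^2(\de\cK_i\cap W)\le C\gamma s_i^2 .
\]
In particular $|x_3|<f(t,x_2)$ on $\cK_i\cap W$. We set $\Omega=W\setminus\bigcup_i\cK_i$. The complement of $\Omega$ is closed, and invariant under translation by any vector that forms an angle at most $\gamma$ with $-e$. So $\Omega$ is a Lipschitz epigraph in the direction $e$. Let $E$ minimize $\pr(\,\cdot\,;B_{11})$ among the subsets of $\Omega$ that coincide with $\Omega\cap\{x_3<0\}$ outside $B_{10}$. Then $E$ is a minimizer in $B_{10}$.

\emph{Step 3: comparison.} For $g$ as above and $a>0$, let $G_a=W\cap\{x_3>g(t,x_2)+a\}$. Comparing $E$ with $E\setminus G_a$, for a.e. $a$ we get
\[
\mu(G_a)\le\Hau^2(E^{(1)}\cap W\cap\de G_a).
\]
We apply the divergence theorem on the bounded set $E\cap G_a$ to the field $\vartheta(t)X$, where $\vartheta$ is non-decreasing, $0\le\vartheta\le1$, and $\vartheta=0$ near $t=0$. By \eqref{eq:calib}, $\dv(\vartheta X)\ge\vartheta\dv X$. Letting $\vartheta\uparrow1$, we find
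\[
\int_{E\cap G_a}\dv X\le P(E;G_a)-\Hau^2(E^{(1)}\cap W\cap\de G_a)\le\Hau^2(\de\Omega\cap G_a).
\]
If $g=f$, the right-hand side vanishes. Letting $a\to0$, we obtain
\begin{equation}\label{eq:trap}
M\cap W\cap\{x_3>f(t,x_2)\}=\emptyset .
\end{equation}
If $g=f_i$, only $\cK_i$ meets $G_a$, and the right-hand side is at most $C\gamma s_i^2$. On $W\cap B_{14s_i}(q_i)$ we have $f_i\le24\e t$ and $\Lambda\ge\e/(4r_i)$. The same argument applies to $\Omega\setminus E$, with $x_3$ replaced by $-x_3$. We translate $q_i$ to the origin and use $s_i$ as the unit of length. Then $24\e t<1/20$ on $B_{14}$, and we conclude that
\begin{equation}\label{eq:vol}
|E\cap B_{14}\cap\{x_3>\tfrac1{20}\}|+|(\Omega\setminus E)\cap B_{14}\cap\{x_3<-\tfrac1{20}\}|\le C\gamma/\e^2 .
\end{equation}

\emph{Step 4: the loops.} We keep the same units. In $B_{14}\cap\{x_1>0\}$, the domain $\Omega$ is the complement of the convex set $\cK_i$. The field $\nabla\dist(\cdot,\cK_i)$ has non-negative divergence. Hence $P(G)\le2\pr(G;\R^3)$ for all sets $G\subset\Omega$ that are compactly contained in $B_{14}\cap\{x_1>0\}$. The proof of Lemma \ref{lem:dens} then yields volume density estimates in this region, with a constant independent of $\gamma$. In view of \eqref{eq:vol}, we can fix $\gamma$, independently of $i$, so small that
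\begin{equation}\label{eq:conf}
M\cap B_{13}\cap\{x_1\ge\tfrac12\}\subset\{|x_3|<\tfrac1{10}\}.
\end{equation}

The axis $\{(1+2\lambda,0,\lambda):\lambda\in\R\}$ of $\cK_i$ does not meet $M$. For $\lambda<1$, it lies in the interior of $\cK_i$. For $1\le\lambda\le5$, we use \eqref{eq:conf}. For $\lambda\ge5$, we use \eqref{eq:trap}, since there $f\le24\e(1+3\lambda)+4<\lambda$.

Finally, for $1/20<\varrho<1/10$ we consider the annulus
\[
\mathcal A_\varrho=\{(1+2z+\varrho\cos\phi,\ \varrho\sin\phi,\ z):\ |z|\le\tfrac15,\ \phi\in\R\},
\]
which lies in $\Omega\cap\{x_1\ge1/2\}$ if $\gamma$ is small. By \eqref{eq:conf} and \eqref{eq:vol}, again for $\gamma$ small, its lower boundary circle lies in the interior of $E$, and its upper one in the interior of $\Omega\setminus E$. The surface $M\cap\Omega$ is smooth near $\mathcal A_\varrho$, and it is transversal to $\mathcal A_\varrho$ for a.e. $\varrho$. Then $M\cap\mathcal A_\varrho$ is a finite union of disjoint simple closed curves, which separates the two boundary circles. One of these curves must wind around the axis of $\cK_i$. Since $M$ does not meet the axis, this curve is not contractible in $M$.

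In the original units, the curve lies in $B_{2s_i}(q_i)$. These curves accumulate at every point of $Z$. So $Z\subset\Gamma$, and the theorem is proved.
\end{proof}

\end{document}
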